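\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qn}[thm]{Question}

\title{Bounded generation for finitely presented simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Brin--Thompson groups $nV$ are boundedly generated for $n\geq 2$, so there exist infinite finitely presented simple groups with bounded generation. More generally we determine exactly which twisted Brin--Thompson groups are boundedly generated. We also embed every finitely presented group in one that is both finitely presented and boundedly generated.
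\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A group is {\bf boundedly generated} if it is the product of finitely many cyclic subgroups. The standard examples are arithmetic or soluble. They include $SL_n(\Z)$ for $n\geq 3$ by \cite{ck}, many other $S$-arithmetic groups of higher rank by \cite{tav}, and the finitely generated soluble minimax groups by \cite{kr}. On the other hand $SL_2(\Z)$ is not boundedly generated, and \cite{crrz} shows that a linear group in characteristic zero which is boundedly generated by semisimple elements is virtually soluble. Thus the property is rare, and it is usually taken as a sign of higher rank.

The examples just given have many quotients. Muranov \cite{mur} showed that this is not forced, by using small cancellation to construct an infinite simple boundedly generated group. His method imposes infinitely many independent relations, and so it leaves the following.

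\begin{qn}\label{q}
Is there an infinite finitely presented simple group which is boundedly generated?
\end{qn}

We know of no earlier example. In this paper we answer the question positively, and the examples are familiar groups. We will need a relative version of bounded generation.

\begin{defn}
A subset of a group $\Gamma$ has {\bf width} at most $M$ in $\Gamma$ if it is contained in $C_1\cdots C_M$ for some cyclic subgroups $C_i$ of $\Gamma$.
\end{defn}

Width is unchanged by conjugation and inversion, and it is subadditive on products of subsets.

Our starting point is Button's study \cite{but} of bounded generation in groups of positive deficiency. He splits such a group as an HNN extension and uses quasimorphisms to dispose of the non-ascending case. The difficulty is then concentrated in strictly ascending HNN extensions. He observes that the normal form $t^{-p}ht^q$ passes bounded generation from the base to such an extension, and he rules out bounded generation for a non-abelian free base by finding mod $p$ homology in finite index subgroups. We use the same mechanism in the opposite direction. In a strictly ascending extension it is enough for a contracted copy of the base to have finite width, and the room left by the contraction can hold a device which lists the elements of the base. This already gives a version of Higman's embedding theorem.

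\begin{thm}[see Theorem \ref{hig}]
There is a finitely presented group which is the product of ten cyclic subgroups and which contains a copy of every finitely presented group.
\end{thm}

That group maps onto $\Z$. To obtain simple groups we find the contraction and the listing device inside the following family, due to Brin \cite{brin} when $G$ is trivial and to Belk and Zaremsky \cite{bz} in general.

\begin{defn}\label{svg}
Let $G$ be a group acting faithfully on a non-empty countable set $S$. Put $C=\{0,1\}^{\N}$ and $X=C^S$. Suppose that $\varphi$ assigns a finite binary word to each $s\in S$, all but finitely many being empty. Let $h_\varphi\colon X\to X$ attach $\varphi(s)$ to the front of the coordinate $s$, for every $s$. The image of $h_\varphi$ is called a {\bf brick}. For $\gamma\in G$ define $\tau_\gamma\colon X\to X$ by $(\tau_\gamma x)(s)=x(\gamma^{-1}s)$. A map $h_\psi\tau_\gamma h_\varphi^{-1}$ between two bricks is {\bf elementary}.

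The {\bf twisted Brin--Thompson group} $SV_G$ consists of the homeomorphisms of $X$ which are elementary on each brick of some finite partition of $X$. If $G$ is trivial and $|S|=n$ then it is the {\bf Brin--Thompson group} $nV$, and $1V$ is Thompson's group $V$.
\end{defn}

By \cite{bz} the group $SV_G$ is always simple, and it is finitely generated exactly when $G$ is finitely generated and has finitely many orbits on $S$. Our main result is as follows.

\begin{thm}[see Theorems \ref{main} and \ref{vnot}]
If $SV_G$ is finitely generated then\\
$\bullet$ either $|S|=1$, so that $SV_G=V$, and this group is not boundedly generated\\
$\bullet$ or $|S|\geq2$ and $SV_G$ is the product of at most $762$ cyclic subgroups.
\end{thm}

Thus $V$ and $2V$ are separated by the same property that separates $SL_2(\Z)$ from $SL_3(\Z)$. We have not tried to make the constant small, but it does not depend on $G$ or $S$.

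\begin{cor}[see Corollary \ref{nv}]
The groups $nV$ for $n\geq 2$ are infinite, simple, finitely presented and boundedly generated.
\end{cor}

\begin{cor}[see Corollary \ref{emb}]
Every finitely generated group embeds quasi-isometrically in a boundedly generated simple group. Every hyperbolic group, every Baumslag--Solitar group and every group $\mathrm{Aut}(F_n)$ embeds in a boundedly generated simple group which is finitely presented.
\end{cor}

Several ideas in the proof come from elsewhere. Belk and Bleak \cite{bb} realised reversible Turing machines as elements of $2V$, and Callard and Salo \cite{cs} used such machines to find a distorted element of $2V$. Erasing auxiliary data by reversing the computation which produced it is due to Bennett \cite{ben}. Lemma \ref{five} is a form of the displacement argument of \cite{bip}, which was applied to groups like $V$ in \cite{gg}. What we add is a fixed machine which turns its running time into an arbitrary word in the generators of $SV_G$, and a fixed machine, in the same group, which applies that word.

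Our examples are far from residually finite. They say nothing about the problem, discussed in \cite{ps}, of whether residually finite boundedly generated groups are linear.

In Section 2 we treat ascending HNN extensions. Section 3 reduces bounded generation of $SV_G$ to a statement about one conjugacy class of involutions in a subgroup. The two machines are built in Section 4 and put together in Section 5, where we also give the applications. The last section deals with $V$.

\section{Strictly ascending HNN extensions}

The following is the observation in \cite[Section 6]{but}, with a weaker hypothesis on the base.

\begin{lemma}\label{hnn}
Let $\theta$ be an injective endomorphism of a group $H$ such that $\theta(H)$ has width at most $M$ in $H$. Then
\[E=\langle H,t\mid tht^{-1}=\theta(h)\mbox{ for }h\in H\rangle\]
is the product of $M+2$ cyclic subgroups.
\end{lemma}
\begin{proof}
Any element of $E$ has the form $t^{-p}ht^q$ with $h\in H$ and $p,q\geq0$. This equals $t^{-p-1}\theta(h)t^{q+1}$, so $E=\langle t\rangle\,\theta(H)\,\langle t\rangle$.
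\end{proof}

Higman \cite{higman} proved that every finitely generated recursively presented group embeds in a finitely presented group, and deduced that some finitely presented group contains all the others. Ascending HNN extensions of such a group were used for a homological purpose in \cite{bdm}. We combine that idea with the embedding of \cite{hnn}.

\begin{thm}\label{hig}
There is a finitely presented group which is the product of ten cyclic subgroups and which contains a copy of every finitely presented group.
\end{thm}
\begin{proof}
Let $H$ be finitely presented and contain every finitely presented group. List the words in its generators recursively as $w_1,w_2,\ldots$. In $H*F(a,b)$ the elements $b^{-n}ab^n$ for $n\geq1$ freely generate a free group. So do the elements $w_na^{-n}ba^n$, as we see by projecting to $F(a,b)$. Hence $H$ embeds in the HNN extension
\[L=\langle H,a,b,z\mid zb^{-n}ab^nz^{-1}=w_na^{-n}ba^n\mbox{ for }n\geq1\rangle.\]
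We have $w_n=z\,b^{-n}\,a\,b^n\,z^{-1}\,a^{-n}\,b^{-1}\,a^n$, so $H$ has width at most 8 in $L$. Now $L$ is finitely generated and recursively presented, so it embeds in $H$. The composite $H\to L\to H$ is an injective endomorphism whose image has width at most 8. The group $E$ of Lemma \ref{hnn} is finitely presented and contains $H$.
\end{proof}

In particular a finitely presented boundedly generated group can have unsolvable word problem.

\section{Twisted Brin--Thompson groups}

From now on $\Gamma=SV_G$. We think of the coordinates of $X$ as {\bf stacks} of binary digits, with the first digit on top. For $s\in S$ and a binary word $u$, let $p_{s,u}\colon X\to X$ place $u$ on top of stack $s$. Such maps commute if they use different stacks, and
\begin{equation}\label{twist}
\tau_\gamma\, p_{s,u}=p_{\gamma s,u}\,\tau_\gamma .
\end{equation}
It will be convenient to allow partial maps and several copies of $X$.

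\begin{defn}
Let $Q,Q'$ be finite sets, whose elements we call {\bf states}. A {\bf table} is a homeomorphism from a clopen subset of $Q\times X$ to a clopen subset of $Q'\times X$ which near each point has the form $(q,x)\mapsto(q',fx)$ for an elementary map $f$.
\end{defn}

The restriction of an elementary map to a smaller brick is elementary. So by compactness the domain of a table has a finite partition into bricks on which it has the form just given. In particular $\Gamma$ is the group of tables from $X$ onto $X$. Inverses and composites of tables are tables. So is a finite union of tables with disjoint domains and disjoint ranges.

For a clopen set $Y\subseteq X$, let $\Gamma(Y)$ be the subgroup of $\Gamma$ fixing every point outside $Y$.

\begin{lemma}\label{ext}
(i) Any two non-empty clopen subsets of $Q\times X$ and $Q'\times X$ are homeomorphic by a table.\\
(ii) If $Y\subseteq X$ is clopen then any table between two proper clopen subsets of $Y$ extends to an element of $\Gamma(Y)$.\\
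(iii) If $Y\subseteq X$ is clopen and non-empty then $\Gamma(Y)\cong\Gamma$. The subgroups $\Gamma(Y)$ for $\emptyset\neq Y\neq X$ are all conjugate in $\Gamma$.
\end{lemma}
\begin{proof}
A clopen set is a finite disjoint union of bricks, and halving a brick raises their number by one. So in (i) we can arrange that the two sets have equally many bricks, and match these by elementary maps. For (ii) apply (i) to the two complements in $Y$. Part (iii) follows from (i) and (ii).
\end{proof}

\begin{lemma}\label{frag}
Partition $X$ into non-empty clopen sets $X_1,X_2,X_3$ and put $\Gamma_i=\Gamma(X\setminus X_i)$. Then $\Gamma=\Gamma_1\Gamma_3\Gamma_2\Gamma_1$.
\end{lemma}
\begin{proof}
Let $g\in\Gamma$ and $Y=gX_1$. As $Y\neq X$, we can write $\{1,3\}=\{i,j\}$ so that $Y\setminus X_i$ is a proper subset of $X\setminus X_i$. By Lemma \ref{ext} some $f\in\Gamma_i$ carries $Y\setminus X_i$ onto a proper, possibly empty, subset of $X_j$. Now $fY$ and $X_1$ are both proper subsets of $X\setminus X_2$, so some $f'\in\Gamma_2$ agrees with $(fg)^{-1}$ on $fY$. Then $f'fg\in\Gamma_1$ and so $g\in\Gamma_i\Gamma_2\Gamma_1$.
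\end{proof}

\begin{defn}
A {\bf swap} of a clopen set $U\subseteq X$ is an involution in $\Gamma(U)$ which exchanges two disjoint non-empty clopen sets, whose union is not all of $U$, and fixes all other points.
\end{defn}

The swaps of $U$ form a single conjugacy class in $\Gamma(U)$. Indeed if $\sigma$ exchanges $B$ with $\sigma B$ and $\sigma'$ exchanges $B'$ with $\sigma'B'$, take a table $f\colon B\to B'$, extend it by $\sigma'f\sigma$ on $\sigma B$, and apply Lemma \ref{ext} (ii).

\begin{lemma}\label{five}
If $\emptyset\neq Y\subsetneq U\subseteq X$ are clopen then every element of $\Gamma(Y)$ is a product of five swaps of $U$.
\end{lemma}
\begin{proof}
As $\Gamma(Y)$ is simple, any $g\in\Gamma(Y)$ is a product $\sigma_1\cdots\sigma_r$ of swaps of $Y$, and we may assume $r\geq 2$. Put $g_j=\sigma_j\cdots\sigma_r$ and $g_{r+1}=1$. Choose disjoint non-empty clopen subsets $Y_1=Y,Y_2,\ldots,Y_r$ and $Y_2',\ldots,Y_r'$ of $U$ whose union is not $U$. Identify each with $Y$ by a table, using the identity for $Y_1$. For $f\in\Gamma(Y)$ write $f^{(j)}$ and $f^{[j]}$ for its copies on $Y_j$ and $Y_j'$. Set
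\[\sigma=\prod_{j=1}^r\sigma_j^{(j)},\qquad
\alpha=\prod_{j=2}^r g_j^{(j-1)},\qquad
\beta=\prod_{j=2}^r g_j^{(j)},\qquad
\delta=\prod_{j=2}^r g_j^{[j]}.\]
The element $\sigma\alpha\beta^{-1}$ acts as $\sigma_1g_2=g$ on $Y_1$, and as $\sigma_jg_{j+1}g_j^{-1}=1$ on $Y_j$ for $j\geq2$. Hence
\[g=\sigma\,(\alpha\delta^{-1})(\delta\beta^{-1}).\]
Here $\sigma$ is a swap of $U$. Let $\pi$ be the swap of $U$ which exchanges each $Y_j'$ with $Y_{j-1}$ using our identifications. Then $\delta=\pi\alpha\pi$, so $\alpha\delta^{-1}=(\alpha\pi\alpha^{-1})\pi$ is a product of two swaps. The same argument applies to $\delta\beta^{-1}$, on exchanging $Y_j'$ with $Y_j$.
\end{proof}

\section{Reversible machines}

In this section we assume that $\Gamma$ is finitely generated, that $|S|\geq2$, and that either $G$ is trivial or $|S|\geq3$. Fix distinct stacks $s_0,s_1$ and a generating set $A=\{a_1,\ldots,a_k\}$ of $\Gamma$ which is closed under inversion.

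We treat the elements of $A$ as letters and add two more, a blank $\square$ and a marker $\#$. Encode these $k+2$ letters by distinct binary words of the same length. Then $p_{s,w}$ makes sense for any word $w$ in these letters, the first letter of $w$ going on top. For a given stack $s$, the maps $p_{s,b}$ for different letters $b$ have disjoint images.

A {\bf program} is a word $w$ in the letters of $A$, and $\overline w$ denotes its reverse. We view $p_{s,w\#}x$ as the data $x$ with the program $w$ lying on top of stack $s$.

Our first machine writes programs, by a depth first search of the tree of words. It has two states $0$ and $1$, and it is the map $e$ given by the following rules, in which $x$ ranges over $X$:
\begin{align*}
(0,p_{s_1,\square}\,x)&\mapsto(0,p_{s_0,a_1}x),\\
(0,p_{s_1,\#}\,x)&\mapsto(1,p_{s_1,\#}\,x),\\
(1,p_{s_0,a_i}x)&\mapsto(0,p_{s_0,a_{i+1}}x)\qquad(1\leq i<k),\\
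(1,p_{s_0,a_k}x)&\mapsto(1,p_{s_1,\square}\,x).
\end{align*}
The domains of the rules are disjoint. So are their ranges: in state 0 they are distinguished by the top letter of $s_0$, and in state 1 by the top letter of $s_1$. Thus $e$ is a table.

\begin{prop}\label{write}
For any program $w$ of length $\ell$ there is $N\geq0$ such that for all $x\in X$,
\[e^N(0,\;p_{s_0,\#}\,p_{s_1,\square^\ell\#}\,x)=(0,\;p_{s_0,w\#}\,p_{s_1,\#}\,x).\]
\end{prop}
\begin{proof}
Write $[i,v,j]$ for $(i,p_{s_0,v\#}\,p_{s_1,\square^j\#}\,x)$, where $v$ is a program. We show by induction on $j$ that the orbit of $[0,v,j]$ reaches $[1,v,j]$, and that on the way it visits $[0,uv,0]$ for every program $u$ of length $j$, all at times which do not depend on $x$.

For $j=0$ this is the second rule. For $j>0$ the first rule leads to $[0,a_1v,j-1]$. The inductive hypothesis takes $[0,a_iv,j-1]$ to $[1,a_iv,j-1]$, visiting all $[0,u'a_iv,0]$ with $|u'|=j-1$. If $i<k$ then the third rule moves on to $[0,a_{i+1}v,j-1]$. If $i=k$ then the fourth rule gives $[1,v,j]$. This proves the claim, and we apply it with $v$ empty and $j=\ell$.
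\end{proof}

Our second machine runs programs. The difficulty is that the program covers part of the data on which it has to act, and an element of $\Gamma$ may need every stack. So we will keep moving the program out of the way.

\begin{defn}
A {\bf routine} from $Q$ to $Q'$ consists of a finite set of states $Z$, containing $Q$ and $Q'$ as disjoint subsets, and a table between clopen subsets of $Z\times X$ whose domain misses $Q'\times X$ and whose range misses $Q\times X$. It takes $\xi$ to $\eta$ {\bf in $n$ steps} if the $n$th iterate of the table is defined at $\xi$ and sends it to $\eta$.
\end{defn}

Any table from a subset of $Q\times X$ to a subset of $Q'\times X$ is a routine of one step, on making $Q$ and $Q'$ disjoint. Routines can be placed side by side on disjoint sets of states. A routine from $Q$ to $Q'$ can also be followed by one from $Q'$ to $Q''$: we let the two sets of states meet exactly in $Q'$ and take the union of the tables. The conditions in the definition ensure that the two domains are disjoint, as are the two ranges.

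For distinct stacks $s,s'$, the {\bf transfer} from $s$ to $s'$ is the following routine from $\{\mathrm{in}\}$ to $\{\mathrm{out}\}$:
\begin{align*}
(\mathrm{in},x)&\mapsto(\mathrm{mid},p_{s',\#}\,x),\\
(\mathrm{mid},p_{s,a}x)&\mapsto(\mathrm{mid},p_{s',a}x)\qquad(a\in A),\\
(\mathrm{mid},p_{s,\#}\,x)&\mapsto(\mathrm{out},x).
\end{align*}
Again the domains are disjoint and so are the ranges. For any program $w$ and any $x$, the transfer takes $(\mathrm{in},p_{s,w\#}x)$ to $(\mathrm{out},p_{s',\overline w\#}x)$ in exactly $|w|+2$ steps.

We now break tables into simple pieces, as in \cite{bz}. A {\bf splitting along $s$} replaces one state $q$ by two states $q_0,q_1$. It sends $(q,p_{s,i}x)$ to $(q_i,x)$ for each digit $i\in\{0,1\}$ and is the identity in all other states. A {\bf twisting} has the form $(q,x)\mapsto(\pi(q),\tau_{\gamma_q}x)$, where $\pi\colon Q\to Q'$ is a bijection and $\gamma_q\in G$.

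\begin{lemma}\label{moves}
Every table from $Q\times X$ onto $Q'\times X$ is a composite of splittings, inverses of splittings and twistings.
\end{lemma}
\begin{proof}
Partition $Q\times X$ into bricks $\{q_i\}\times h_{\varphi_i}(X)$, for $i$ in a finite set $I$, on which the table is elementary. The table is then $\Psi\Theta\Phi^{-1}$, where $\Theta$ is a twisting of $I\times X$, the map $\Phi\colon I\times X\to Q\times X$ is $(i,x)\mapsto(q_i,h_{\varphi_i}x)$, and $\Psi$ has the same form as $\Phi$. So it is enough to deal with $\Phi$.

Choose $m$ and a finite set $S_0\subseteq S$ such that the words $\varphi_i(s)$ have length at most $m$ and are empty for $s\notin S_0$. Let $J$ index the bricks of $Q\times X$ which prescribe exactly $m$ digits on each stack in $S_0$ and none elsewhere. These refine our partition. Removing the prescribed digits one at a time gives a composite of splittings $Q\times X\to J\times X$. Removing those not already prescribed by $\varphi_i$ gives a composite of splittings $I\times X\to J\times X$. Up to renaming states, which is a twisting, the second map is $\Phi$ followed by the first.
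\end{proof}

\begin{prop}\label{under}
Let $f$ be a table from $Q\times X$ onto $Q'\times X$. There is a routine from $Q$ to $Q'$ and a function $T\colon\N\to\N$ as follows. If $f(q,x)=(q',x')$ and $w$ is any program then the routine takes $(q,p_{s_0,w\#}x)$ to $(q',p_{s_0,w\#}x')$ in exactly $T(|w|)$ steps.
\end{prop}
\begin{proof}
The conclusion passes to composites, so we need only consider the maps in Lemma \ref{moves}.

If $f$ or its inverse is a splitting along some $s\neq s_0$ then $f$ commutes with $p_{s_0,w\#}$, and we use $f$ itself.

If $f$ or its inverse is a splitting along $s_0$, we first perform a transfer from $s_0$ to $s_1$ in every state. We then apply $f$, which commutes with $p_{s_1,\overline w\#}$, and finally transfer from $s_1$ to $s_0$ in every state. The program has been reversed twice, and the time taken is $2|w|+5$.

If $f$ is a twisting, we apply it first. By (\ref{twist}) the program now lies on stack $\gamma_qs_0$ in the state $\pi(q)$. Our assumptions on $G$ and $S$ provide a stack $s'$ different from both $s_0$ and $\gamma_qs_0$. In this state we transfer from $\gamma_qs_0$ to $s'$ and then from $s'$ to $s_0$. Again the program is reversed twice, and the time is $2|w|+5$ for every $q$.
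\end{proof}

\begin{prop}\label{run}
There is a finite set of states $Z$ containing a state $0$, and a table $c$ between clopen subsets of $Z\times X$, as follows. For any program $w=b_1\cdots b_\ell$ with $\ell\geq1$ there is $N'\geq 0$ such that for all $x\in X$,
\[c^{N'}(0,p_{s_0,w\#}\,x)=(0,p_{s_0,w\#}\,gx),\qquad\mbox{where }g=b_\ell\cdots b_1\in\Gamma.\]
\end{prop}
\begin{proof}
Form a routine from $\{0\}$ to $\{0''\}$ out of the following five, in order. The intermediate sets of states are copies of $A$, until we reach the single state $0'$.
\begin{enumerate}
\item The table $(0,p_{s_0,a}x)\mapsto(a,x)$, for $a\in A$.
\item The routine of Proposition \ref{under} for the table $(a,x)\mapsto(a,ax)$ of $A\times X$.
\item A transfer from $s_0$ to $s_1$ in each state $a$.
\item The table $(a,x)\mapsto(0',p_{s_1,a}x)$.
\item A transfer from $s_1$ to $s_0$.
\end{enumerate}
For $a\in A$ and a program $v$, the five stages have the effect
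\begin{multline*}
(0,p_{s_0,av\#}\,x)\to(a,p_{s_0,v\#}\,x)\to(a,p_{s_0,v\#}\,ax)\to(a,p_{s_1,\overline v\#}\,ax)\\
\to(0',p_{s_1,a\overline v\#}\,ax)\to(0'',p_{s_0,va\#}\,ax),
\end{multline*}
and the number of steps depends only on $|v|$. Now identify the states $0''$ and $0$. The result $c$ is still a table, because the domain of our routine misses $\{0''\}\times X$ and its range misses $\{0\}\times X$. Each round applies the top letter of the program to the data and moves that letter to the bottom of the program. After $\ell$ rounds the program is $w$ again and the data is $b_\ell\cdots b_1x$.
\end{proof}

\section{Bounded generation}

We can now show that a set of finite width imitates the whole of $\Gamma$ on a fixed clopen set.

\begin{prop}\label{imit}
Under the assumptions of Section 4, there is a clopen set $\emptyset\neq U\subsetneq X$ and a subset $K\subseteq\Gamma$ of width at most $9$ such that every element of $\Gamma(U)$ agrees on $U$ with an element of $K$.
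\end{prop}
\begin{proof}
Take a finite set $Z$ containing the states of both $e$ and $c$, with the state $0$ in common. We define three more tables with domain $\{0\}\times X$:
\[t(0,x)=(0,p_{s_1,\square}\,x),\quad \mu(0,x)=(0,p_{s_0,\#}\,p_{s_1,\#}\,x),\quad \nu(0,x)=(0,p_{s_1,\#}\,x).\]
Use Lemma \ref{ext} (i) to identify $Z\times X$ with a proper clopen subset of $X$, and let $U$ be the image of $\{0\}\times X$. By Lemma \ref{ext} (ii) the tables $t,\mu,\nu,e,c$ extend to elements of $\Gamma$. We fix such extensions and give them the same names. Put
\[K=\langle\mu\rangle\langle t\rangle\langle e\rangle\langle\nu\rangle\langle c\rangle\langle\nu\rangle\langle e\rangle\langle t\rangle\langle\mu\rangle.\]

An element of $\Gamma(U)$ acts on $U$ as $(0,x)\mapsto(0,gx)$ for some $g\in\Gamma$. Write $g=b_\ell\cdots b_1$ with $\ell\geq1$ and $b_i\in A$. Let $N$ and $N'$ be given by Propositions \ref{write} and \ref{run} for the program $w=b_1\cdots b_\ell$, and set $W=\nu^{-1}e^Nt^\ell\mu$. Then
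\[W(0,x)=(0,p_{s_0,w\#}\,x)\qquad\mbox{for all }x\in X.\]
Therefore $c^{N'}W(0,x)=W(0,gx)$, so that $W^{-1}c^{N'}W\in K$ sends $(0,x)$ to $(0,gx)$.
\end{proof}

Note that $t$ conjugates $\Gamma(U)$ properly into itself, so it plays the part of the stable letter in Lemma \ref{hnn}. The contraction $t^\ell$ supplies the $\ell$ blank cells on which the program is written. We have no control of $W^{-1}c^{N'}W$ outside $U$, but conjugation removes this problem.

\begin{thm}\label{main}
If $|S|\geq2$ and $SV_G$ is finitely generated then it is the product of at most $762$ cyclic subgroups. If moreover $G$ is trivial or $|S|\geq3$ then $380$ cyclic subgroups suffice.
\end{thm}
\begin{proof}
First suppose that $G$ is trivial or $|S|\geq3$, and take $U,K$ from Proposition \ref{imit}. Fix a swap $\sigma$ of $U$. Any swap of $U$ equals $f\sigma f^{-1}$ for some $f\in\Gamma(U)$. Choose $\kappa\in K$ agreeing with $f$ on $U$. Then $f^{-1}\kappa$ fixes $U$ pointwise, so it commutes with $\sigma$ and
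\[f\sigma f^{-1}=\kappa\sigma\kappa^{-1}\in K\langle\sigma\rangle K^{-1}.\]
Thus the set of swaps of $U$ has width at most 19. By Lemma \ref{five}, the subgroup $\Gamma(Y)$ has width at most 95 in $\Gamma$ whenever $\emptyset\neq Y\subsetneq U$ is clopen. The subgroups $\Gamma_i$ in Lemma \ref{frag} are conjugate to this one by Lemma \ref{ext} (iii). Hence $\Gamma$ has width at most $380$.

The only case left is when $|S|=2$ and $G=\{1,\gamma\}$ has order two. Here $\Gamma$ contains $2V$, which is finitely generated and so has width at most 380. Fix a brick $B=h_\varphi(X)\neq X$ and let $\omega\in\Gamma$ equal $h_\varphi\tau_\gamma h_\varphi^{-1}$ on $B$ and the identity elsewhere. Given $g\in\Gamma$, describe it by elementary maps and let $Y$ be the union of the bricks on which $\gamma$ is used. If $Y=\emptyset$ then $g\in2V$, and if $Y=X$ then $g\tau_\gamma\in2V$. Otherwise take $f\in2V$ with $fY=B$, whereupon $gf^{-1}\omega^{-1}\in2V$. So $\Gamma=2V\cdot\langle\omega\rangle\cdot2V\cdot\langle\tau_\gamma\rangle$ has width at most $762$.
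\end{proof}

This answers Question \ref{q}.

\begin{cor}\label{nv}
The groups $nV$ for $n\geq2$ form an infinite family of pairwise non-isomorphic infinite simple groups which are finitely presented, indeed of type $F_\infty$, and boundedly generated.
\end{cor}
\begin{proof}
These groups are finitely presented by \cite{hm}, of type $F_\infty$ by \cite{fmwz} and pairwise non-isomorphic by \cite{bl}. Now apply Theorem \ref{main}.
\end{proof}

\begin{cor}\label{emb}
(i) Every finitely generated group embeds quasi-isometrically as a subgroup of a simple group which is the product of $380$ cyclic subgroups.\\
(ii) Any subgroup of a finitely presented twisted Brin--Thompson group embeds in a finitely presented boundedly generated simple group. This applies to hyperbolic groups, to $\mathrm{Aut}(F_n)$, to Baumslag--Solitar groups and to the groups $F_n\rtimes\Z$.
\end{cor}
\begin{proof}
For (i), given a finitely generated group $H$ let $G=H\times\Z$ act on $S=G$ by translation. Then $SV_G$ is finitely generated and $\gamma\mapsto\tau_\gamma$ is a quasi-isometric embedding, by \cite{bz}. So Theorem \ref{main} applies.

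The first statement in (ii) follows from Theorem \ref{main} and the inclusion of $V$ in $2V$. The groups listed embed in finitely presented twisted Brin--Thompson groups by \cite{bbmz} for the first class, \cite{bfhz} for the second and \cite{blw} for the last two.
\end{proof}

\section{Thompson's group $V$}

Both of our machines need a second stack. We finish by showing that the theorem does too. Neither of the obstructions in \cite{but} is available here. The group $V$ has no proper subgroups of finite index, and Lemmas \ref{frag} and \ref{five} write each element as a product of boundedly many involutions, so all homogeneous quasimorphisms vanish. Instead we measure how much the tree of an element branches.

Say that $g\in V$ is {\bf regular} at a binary word $w$ if there is a word $w'$ with $g(wx)=w'x$ for all $x\in C$. The words at which $g$ is not regular form a finite set $R(g)$, which is closed under taking prefixes. A {\bf tree with $r$ levels} is a family of words $w_\epsilon$, indexed by the binary words $\epsilon$ of length less than $r$, in which $w_{\epsilon0}$ and $w_{\epsilon1}$ are always incomparable extensions of $w_\epsilon$. The word $w_\epsilon$ is on level $|\epsilon|+1$. Let $\rho(g)\geq0$ be the largest number of levels of a tree contained in $R(g)$.

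\begin{lemma}\label{rho}
We have $\rho(gh)\leq\rho(g)+\rho(h)$ for all $g,h\in V$, and $\rho$ is bounded on every cyclic subgroup of $V$.
\end{lemma}
\begin{proof}
Suppose that $R(gh)$ contains a tree with $\rho(g)+\rho(h)+1$ levels. Some word $w$ on level $\rho(h)+1$ lies outside $R(h)$, since $R(h)$ is closed under prefixes. If $h(wx)=w'x$ then $wu\in R(gh)$ exactly when $w'u\in R(g)$. So the part of the tree extending $w$ gives a tree in $R(g)$ with $\rho(g)+1$ levels, which is a contradiction.

For the second part it is now enough to bound $\rho(g^n)$ for $n\geq0$, and we may replace $g$ by a positive power. We use the description of the dynamics of $g$ in \cite[Section 10]{brin}, for which see also \cite{hum}. After passing to a power, $g$ fixes a clopen set $C_0$ pointwise and has finitely many other fixed points, each attracting or repelling. On any compact set missing $C_0$ and the repelling points, the positive powers of $g$ converge uniformly to the set of attracting points.

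Each attracting point lies in a cone $uC$ on which $g(ux)=uvx$ for a non-empty word $v$. The repelling points have the form $u_jv_jv_j\cdots$, where $g(u_jv_jx)=u_jx$ and the cones $u_jC$ are disjoint. Let $E$ be the complement of the cones $u_jv_jC$. Some power $g^m$ sends $E$ into the union of $C_0$ and the attracting cones. On any cone lying in $C_0$ or in an attracting cone, all positive powers of $g$ are regular. Hence there is $D\geq1$, which we take to exceed every $|u_jv_j|$, such that all positive powers of $g$ are regular at $w$ whenever $|w|\geq D$ and $wC\subseteq E$.

Any other word of length at least $D$ has the form $w=u_jv_j^iz$, where $i\geq1$ and $z$ does not begin with $v_j$. The elements $g,\ldots,g^i$ are regular at $w$, and $g^i$ sends $wC$ to $u_jzC$. If $|z|\geq D$ then this cone lies in $E$, so again all positive powers are regular at $w$. Consequently any word in $R(g^n)$ becomes empty, or a prefix of a repelling point, on deleting fewer than $D$ final letters.

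Now take a tree in $R(g^n)$ with $r>D$ levels. Each word on level $r-D$ has an extension in $R(g^n)$ which is at least $D$ letters longer, so it is a prefix of a repelling point. There are $2^{r-D-1}$ such words and they are pairwise incomparable. Thus $2^{r-D-1}$ is at most the number of repelling points, which bounds $r$ independently of $n$.
\end{proof}

\begin{thm}\label{vnot}
Thompson's group $V$ is not boundedly generated.
\end{thm}
\begin{proof}
By Lemma \ref{rho} the function $\rho$ is bounded on every subset of finite width. But if $g_n\in V$ changes the $n$th digit of each point and no other, then $R(g_n)$ consists of all words of length less than $n$. So $\rho(g_n)=n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bdm} G. Baumslag, E. Dyer and C. F. Miller III, \emph{On the integral homology of finitely presented groups}, Topology 22 (1983), 27--46.

\bibitem{bb} J. Belk and C. Bleak, \emph{Some undecidability results for asynchronous transducers and the Brin--Thompson group $2V$}, Trans. Amer. Math. Soc. 369 (2017), 3157--3172.

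\bibitem{bbmz} J. Belk, C. Bleak, F. Matucci and M. C. B. Zaremsky, \emph{Hyperbolic groups satisfy the Boone--Higman conjecture}, arXiv preprint, 2023.

\bibitem{bfhz} J. Belk, F. Fournier-Facio, J. Hyde and M. C. B. Zaremsky, \emph{Boone--Higman embeddings of $\mathrm{Aut}(F_n)$ and mapping class groups of the punctured sphere}, arXiv preprint, 2025.

\bibitem{bz} J. Belk and M. C. B. Zaremsky, \emph{Twisted Brin--Thompson groups}, Geom. Topol. 26 (2022), 1189--1223.

\bibitem{ben} C. H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. 17 (1973), 525--532.

\bibitem{bl} C. Bleak and D. Lanoue, \emph{A family of non-isomorphism results}, Geom. Dedicata 146 (2010), 21--26.

\bibitem{brin} M. G. Brin, \emph{Higher dimensional Thompson groups}, Geom. Dedicata 108 (2004), 163--192.

\bibitem{bip} D. Burago, S. Ivanov and L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008), 221--250.

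\bibitem{but} J. O. Button, \emph{Rank 1 phenomena for groups of positive deficiency}, arXiv preprint, 2025.

\bibitem{blw} K.-U. Bux, C. Llosa Isenrich and X. Wu, \emph{On the Boone--Higman conjecture for groups acting on locally finite trees}, arXiv preprint, 2024.

\bibitem{cs} A. Callard and V. Salo, \emph{Distortion element in the automorphism group of a full shift}, Ergodic Theory Dynam. Systems 44 (2024).

\bibitem{ck} D. Carter and G. Keller, \emph{Bounded elementary generation of $SL_n(\mathcal O)$}, Amer. J. Math. 105 (1983), 673--687.

\bibitem{crrz} P. Corvaja, A. S. Rapinchuk, J. Ren and U. M. Zannier, \emph{Non-virtually abelian anisotropic linear groups are not boundedly generated}, Invent. Math. 227 (2022), 1--26.

\bibitem{fmwz} M. G. Fluch, M. Marschler, S. Witzel and M. C. B. Zaremsky, \emph{The Brin--Thompson groups $sV$ are of type $F_\infty$}, Pacific J. Math. 266 (2013), 283--295.

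\bibitem{gg} \'S. R. Gal and J. Gismatullin, \emph{Uniform simplicity of groups with proximal action}, Trans. Amer. Math. Soc. Ser. B 4 (2017), 110--130.

\bibitem{hm} J. Hennig and F. Matucci, \emph{Presentations for the higher-dimensional Thompson groups $nV$}, Pacific J. Math. 257 (2012), 53--74.

\bibitem{higman} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.

\bibitem{hnn} G. Higman, B. H. Neumann and H. Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. 24 (1949), 247--254.

\bibitem{hum} S. Hurtado and E. Militon, \emph{Distortion and Tits alternative in smooth mapping class groups}, Trans. Amer. Math. Soc. 371 (2019), 8587--8623.

\bibitem{kr} P. H. Kropholler, \emph{On finitely generated soluble groups with no large wreath product sections}, Proc. London Math. Soc. 49 (1984), 155--169.

\bibitem{mur} A. Muranov, \emph{Diagrams with selection and method for constructing boundedly generated and boundedly simple groups}, Comm. Algebra 33 (2005), 1217--1258.

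\bibitem{ps} L. Pyber and D. Segal, \emph{Finitely generated groups with polynomial index growth}, J. Reine Angew. Math. 612 (2007), 173--211.

\bibitem{tav} O. I. Tavgen', \emph{Bounded generability of Chevalley groups over rings of $S$-integer algebraic numbers}, Izv. Akad. Nauk SSSR Ser. Mat. 54 (1990), 97--122.

\end{thebibliography}

\end{document}
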